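\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\bw}{\beta_c^{\mathrm w}}
\newcommand{\bfr}{\beta_c^{\mathrm f}}
\newcommand{\muw}{\mu^{\mathrm w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cov}{\operatorname{Cov}}
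\newcommand{\1}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bfseries Potts models on transitive graphs:\\ locality and its failure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duminil-Copin and Tassion conjectured that the critical point of the wired random-cluster model is continuous under local convergence of transitive graphs of superlinear growth. We disprove this for every real cluster weight $q>2$, and prove a corrected form for every integer $q\ge3$: all limit points of the sequence of critical points lie between the wired and free critical points of the limit graph. In particular, the conjecture holds for these Potts models whenever the limit graph is amenable. For amenable graphs converging to a regular tree we compute the limit exactly, and it lies strictly between the two. The positive results come from a uniform criterion for order that involves only one value of the magnetic field. We carry this information through all larger scales using Tessera and Tointon's structure theory for balls of polynomial volume.
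\end{abstract}

\tableofcontents

\section{Introduction}

Schramm's locality conjecture, now a theorem of Easo and Hutchcroft, says that the critical probability of Bernoulli percolation on a transitive graph of superlinear growth is determined, to any given accuracy, by a single large ball. Duminil-Copin and Tassion conjectured that the same holds for every random-cluster model, and hence for the critical temperature of every Potts model.

This paper concerns their conjecture for cluster weights $q>2$, the range in which the phase transition can be discontinuous. We show that it is false throughout this range. For integer $q$ we then show that the failure is confined to the gap between the wired and free critical points of the limit graph. That gap is empty for amenable graphs, so the conjecture is true at every amenable limit.

The geometric input is the work of Tessera and Tointon \cite{TT}. They show that a polynomial bound on the volume of one ball controls the structure of all larger balls, with sharp bounds on dimension and index. For us this means that a transitive graph of superlinear growth either grows at least cubically at every scale, or does so up to one particular scale and is uniformly modelled on $\Z^2$ from then on. We propagate order by a correlation inequality in the first regime and by a Peierls argument in the second.

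\subsection{A brief history of locality}

A \emph{transitive graph} will always be infinite, connected, locally finite and vertex-transitive. We write $V(r)$ for the number of vertices in a ball of radius $r$, and say that the growth is \emph{superlinear} if $V(r)/r$ is unbounded. We write $\G_n\to\G$ if for each $r$ the rooted balls of radius $r$ in $\G_n$ and $\G$ are isomorphic for all large $n$.

We parametrise the random-cluster model with cluster weight $q$ by an inverse temperature $\beta$, so that its edge parameter is $p=1-e^{-\beta}$. Let $\bw(\G)$ and $\bfr(\G)$ be the thresholds for the existence of an infinite cluster under the wired and free measures. For integer $q$, the first is the threshold for spontaneous magnetisation in the $q$-state Potts model. For $q\ge1$ we have $\bw\le\bfr$, with equality when $\G$ is amenable \cite{Jon}. Both are finite precisely when the growth is superlinear, by \cite{DGRSY} and comparison with Bernoulli percolation.

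Schramm's conjecture is the case $q=1$ of the following statement.

\begin{conjecture}[Duminil-Copin--Tassion {\cite[Conjecture 1]{DT}}]\label{conj}
Fix $q>0$. If $\G_n\to\G$ are transitive graphs and $\bw(\G_n)<\infty$ for all $n$, then $\bw(\G_n)\to\bw(\G)$.
\end{conjecture}

The case $q=1$ first appeared in \cite{BNP}. Hutchcroft \cite{Hut} proved it under uniform exponential growth, and Contreras, Martineau and Tassion \cite{CMT} proved it under polynomial growth. Easo and Hutchcroft \cite{EH} then proved it in general. The last two papers already make use of Tessera and Tointon's finitary structure theory. A version for site percolation was recently given by Tran and Nguyen \cite{TN}.

For general $q\ge1$, one half of the conjecture follows from the sharpness theorem of Duminil-Copin, Raoufi and Tassion \cite{DRT}.

\begin{theorem}[{\cite[Proposition 1 and its proof]{DT}}]\label{thm:DT}
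Let $q\ge1$.
\begin{enumerate}[label=(\roman*)]
\item Given $d\in\N$ and $p\in(0,1)$, there is $c>0$ such that on every transitive graph of degree $d$ the wired percolation probability at $p$ is at least $c(p-p_c)$, where $p_c=1-e^{-\bw}$.
\item If $\G_n\to\G$ then $\liminf_n\bw(\G_n)\ge\bw(\G)$.
\end{enumerate}
\end{theorem}

In the other direction, Duminil-Copin and Tassion proved Conjecture \ref{conj} for integer $q\ge2$ and the sequence $\Z^r\times(\Z/2n\Z)^{d-r}\to\Z^d$ with $r\ge3$. Their proof uses reflection positivity, which is not available on a general graph. Among Potts models with $q\ge3$, this is the closest earlier result that we know of. For the Ising model on $\Z^d$ there is also Bodineau's theorem on slabs \cite{Bod}, of which Severo \cite{Sev} has given a short proof.

\subsection{Outline of new results}

Write $T_d$ for the $d$-regular tree, and for $d\ge3$ and $q>2$ set
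\[
\beta_*=\log\frac{q-2}{(q-1)^{1-2/d}-1}.
\]
This number is known as the point at which the limiting free energy of \emph{finite} $d$-regular graphs of large girth is singular \cite{DMSS,BBC}. The critical points of the tree itself were studied by H\"aggstr\"om \cite{Hag}.

\begin{theorem}[failure of locality]\label{thm:tree}
Let $q>2$ be real and let $d\ge3$. Suppose $\G_n\to T_d$, where the $\G_n$ are amenable transitive graphs of superlinear growth. Then
\[
\bw(T_d)<\beta_*<\bfr(T_d)\qquad\text{and}\qquad\liminf_{n\to\infty}\bw(\G_n)\ge\beta_*.
\]
If $q$ is an integer then $\bw(\G_n)\to\beta_*$.
\end{theorem}

Our main positive result says that the limit can never leave the interval that appears here. It assumes nothing about amenability or unimodularity.

\begin{theorem}[locality up to boundary conditions]\label{thm:main}
Let $q\ge3$ be an integer. Suppose $\G_n\to\G$, where the $\G_n$ are transitive graphs of superlinear growth. Then
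\[
\bw(\G)\le\liminf_{n\to\infty}\bw(\G_n)\le\limsup_{n\to\infty}\bw(\G_n)\le\bfr(\G).
\]
\end{theorem}

The first inequality is Theorem \ref{thm:DT}, and the last is new. It follows from Theorem \ref{thm:criterion} below, which says roughly that a Potts model that is appreciably magnetised by one sufficiently weak field is spontaneously magnetised at a slightly lower temperature. The meaning of `sufficiently weak' depends on the graph only through its degree.

\subsection{First corollaries}

\begin{corollary}
Conjecture \ref{conj} is false for every real $q>2$, even for Cayley graphs of degree $4$.
\end{corollary}
\begin{proof}
Let $\G_n$ be the standard Cayley graph of the free nilpotent group of rank $2$ and class $n$. It is amenable and has superlinear growth. Free groups are residually nilpotent, so $\G_n\to T_4$, and Theorem \ref{thm:tree} applies.
\end{proof}

Since $\bw(\G_n)=\bfr(\G_n)$ in this example, it also shows that for integer $q\ge3$ the conjecture cannot be rescued by using free boundary conditions throughout. On the other hand, Theorem \ref{thm:main} immediately gives the following.

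\begin{corollary}[locality at amenable limits]\label{cor:amenable}
For every integer $q\ge3$, Conjecture \ref{conj} holds whenever $\G$ is amenable.
\end{corollary}

For these $q$ this contains the theorem of Duminil-Copin and Tassion on tori, together with the case $r=2$ that they left open. It applies equally to amenable limits of intermediate or exponential growth.

\begin{remark*}
We do not treat $q\le2$, and we have not been able to prove Theorem \ref{thm:main} for non-integer $q$. The obstacle is Proposition \ref{prop:MMP}, whose proof uses the group $\Z/q\Z$.
\end{remark*}

\subsection{Overview of the argument}

A field $h$ changes the free energy by at most $h$ per vertex. At a typical temperature it therefore changes nearest-neighbour correlations by roughly $h$ at most. An inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP} then shows that the field has little effect on correlations at distances $L$ much smaller than $h^{-1/2}$. So if the model is magnetised in the field $h$, it is ordered on balls of radius $L$ with no field at all. Such balls are aligned by any field much larger than $1/V(L)$. When the growth is faster than quadratic this field can be smaller than $h$, and we may iterate.

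The qualitative principle that nearest-neighbour correlations determine longer ones is due to Lebowitz \cite{Leb} for the Ising model. It was extended to other abelian spin systems in \cite{MMP,Pf}, and Lebowitz and Pfister \cite{LPf} summed an inequality of this kind along lines to bound surface tension. What we add is a quantitative form that can be iterated on an arbitrary transitive graph.

The iteration can stop for two reasons. The field may become smaller than the Cheeger constant, in which case we finish with a differential inequality. Or the graph may become two-dimensional, in which case we finish with a block argument. In both cases it is the structure theory of \cite{TT} that makes the two ranges of scales meet.

\section{Precise statement of the one-scale criterion}

Let $W$ be a finite set, and assign a coupling $J_e\ge0$ to each pair $e$ of elements of $W$. The \emph{random-cluster measure} gives a set $\omega$ of pairs probability proportional to
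\[
q^{k(\omega)}\prod_{e\in\omega}(e^{J_e}-1),
\]
where $k(\omega)$ is the number of components, or \emph{clusters}, of the graph $(W,\omega)$. We write $x\lr y$ for the event that $x$ and $y$ lie in the same cluster, and $\tau_J(x,y)$ for its probability.

Now let $\Lambda$ be a finite set of vertices of a transitive graph $\G$, and let $\hh=(h_x)\in[0,\infty)^\Lambda$. Take $W=\Lambda\cup\{\gh\}$, where $\gh$ is an extra \emph{ghost} vertex. Put coupling $\beta$ on the edges of $\G$ inside $\Lambda$, coupling $h_x$ on the pair $x\gh$, and coupling $0$ elsewhere. We write $\tau_{\Lambda,\beta,\hh}$ for the resulting connection probabilities, and call
\[
\mu_{\Lambda,\beta,\hh}(x)=\tau_{\Lambda,\beta,\hh}(x,\gh)
\]
the \emph{magnetisation} at $x$. A scalar $h$ denotes a constant field. The \emph{wired} magnetisation $\muw_{\Lambda,\beta,h}$ is obtained by identifying every vertex outside $\Lambda$ with $\gh$. Equivalently, it corresponds to the field
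\begin{equation}\label{eq:wired}
h_x=h+\beta\,\#\{y\notin\Lambda:y\sim x\}.
\end{equation}
Fix a vertex $o$, write $B(x,r)$ for the ball of radius $r$ about $x$, and set
\[
M_N(\beta,h)=\mu_{B(o,N),\beta,h}(o),\qquad M(\beta,h)=\inf_{\Lambda\ni o}\muw_{\Lambda,\beta,h}(o).
\]

\begin{theorem}[one-scale criterion for order]\label{thm:criterion}
Let $q\ge3$ and $d$ be integers, let $\beta,\eps>0$, and let $m\in(0,1]$. Then there exists $h=h(q,d,\beta,\eps,m)>0$ such that if $\G$ is a transitive graph of degree $d$ and superlinear growth with
\[
M(\beta,h)\ge m,
\]
then $\bw(\G)\le\beta+\eps$.
\end{theorem}

\begin{remark*}
The graphs $\Z\times(\Z/n\Z)^2$ show that the growth hypothesis is necessary.
\end{remark*}

\section{Background and notation}

The notation $X\ll Y$, $Y\gg X$ or $X=O(Y)$ means that $X\le CY$ for a constant $C$, which is absolute unless we indicate otherwise. We write $X\asymp Y$ if $X\ll Y\ll X$. We set $t_+=\max\{t,0\}$ and $\N_0=\N\cup\{0\}$, and $|\cdot|$ is the supremum norm on $\Z^2$. Until Section \ref{sec:girth}, $q\ge3$ is an integer.

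\subsection{Transitive graphs}

For a finite set $A$ of vertices, $\partial A$ is the set of edges with exactly one endpoint in $A$. The \emph{Cheeger constant} is $\iota=\iota(\G)=\inf_A|\partial A|/|A|$, and $\G$ is \emph{amenable} if $\iota=0$. Graphs of polynomial growth are amenable.

We use the following special cases of the results of \cite{TT}.

\begin{theorem}[Tessera--Tointon {\cite[Corollaries 1.16 and 7.2]{TT}}]\label{thm:TT}
For each $D\in\N$ there are $\eps_D>0$ and $n_D\ge2$ such that the following hold for every transitive graph $\G$ with $V(n)\le\eps_Dn^{D+1}$ for some $n\ge n_D$.
\begin{enumerate}[label=(\roman*)]
\item We have $V(r)\ll_D(r/n)^{1+D(D-1)/2}\,V(n)$ for all $r\ge n$.
\item If $D=2$, there is a normal subgroup $H$ of $\Aut(\G)$ whose orbits have diameter at most $n$, such that $\Aut(\G)/H$ has a two-generated abelian subgroup of index at most $12$ acting freely on the quotient graph $\G/H$.
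\end{enumerate}
\end{theorem}

Given $L\in\N$ and a vertex $x$, choose $y$ uniformly in $B(x,L)$ and then choose a geodesic $\gamma$ from $x$ to $y$ uniformly. We write $\Prob_x$ and $\E_x$ for the corresponding probability and expectation.

\begin{lemma}\label{lem:paths}
If $\iota(\G)<1$ then $\sum_x\Prob_x(z\in\gamma\setminus\{y\})\le L$ for every vertex $z$.
\end{lemma}
\begin{proof}
If $\Aut(\G)$ is not unimodular then some orbit of oriented edges forms a digraph whose in-degree and out-degree differ \cite[\S8.2]{LP}. Comparing the numbers of its arcs entering and leaving a finite set $A$ gives $|\partial A|\ge|A|$. So $\Aut(\G)$ is unimodular. The mass-transport principle \cite[\S8.2]{LP} now gives $\sum_x\Prob_x(\gamma_i=z)=\sum_x\Prob_z(\gamma_i=x)\le1$, where $\gamma_i$ is the vertex of $\gamma$ at time $i$ if there is one. Sum over $0\le i<L$.
\end{proof}

\subsection{The random-cluster and Potts models}

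The facts in this subsection are standard; see \cite[Chapters 1 and 3--5]{Gri}.

The random-cluster measure satisfies the FKG inequality and is stochastically increasing in the couplings. Hence all the quantities defined above are increasing in $\beta$ and in the field. The free magnetisation increases with $\Lambda$ and the wired one decreases, so
\begin{equation}\label{eq:sandwich}
\mu_{\Lambda,\beta,h}(x)\le M(\beta,h)\le\muw_{\Lambda,\beta,h}(x)\qquad(x\in\Lambda).
\end{equation}
The number $M(\beta,0)$ is the wired percolation probability. Since $M(\beta,\cdot)$ is an infimum of continuous increasing functions,
\begin{equation}\label{eq:rightcts}
M(\beta,0)=\lim_{h\downarrow0}M(\beta,h).
\end{equation}

Suppose the field is zero, and condition on all edges not inside a finite set $U$. The conditional law of the edges inside $U$ stochastically dominates the free measure on $U$, and has density at most $q^{|\partial U|}$ with respect to it. We refer to these two facts as \emph{comparison of boundary conditions}.

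The \emph{Potts measure} with couplings $J$ gives $\theta\in(\frac{2\pi}q\Z/2\pi\Z)^W$ probability proportional to $\exp(\sum_{xy}J_{xy}\1[\theta_x=\theta_y])$. It is obtained by giving the clusters of $\omega$ independent uniform spins. In particular, the probability that $\theta_x=\theta_y$ is $\frac1q+\frac{q-1}q\tau_J(x,y)$, and so
\begin{equation}\label{eq:deriv}
\frac{\partial\tau_J(x,y)}{\partial J_{uv}}=\frac q{q-1}\Cov\big(\1[\theta_x=\theta_y],\1[\theta_u=\theta_v]\big)=\frac{\partial\tau_J(u,v)}{\partial J_{xy}}.
\end{equation}
Write $Z_\Lambda(\beta,\hh)$ for the Potts partition function on $\Lambda\cup\{\gh\}$ with $\theta_\gh=0$. Differentiating in $h$ and using \eqref{eq:sandwich} gives
\begin{equation}\label{eq:pressure}
\log\frac{Z_\Lambda(\beta,h)}{Z_\Lambda(\beta,0)}\le h|\Lambda|\Big(\frac1q+\frac{q-1}qM(\beta,h)\Big).
\end{equation}

\section{The scale at which a graph becomes two-dimensional}

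\begin{definition*}[chart]
An \emph{$R$-chart} on a transitive graph $\G$ is a map $\pi:\G\to\Z^2$ such that
\begin{enumerate}[label=(C\arabic*)]
\item $|\pi(x)-\pi(y)|\le\dist(x,y)\le90|\pi(x)-\pi(y)|+R$ for all vertices $x,y$;
\item for each $z\in\Z^2$ there is $g\in\Aut(\G)$ with $\pi\circ g=\pi+z$.
\end{enumerate}
\end{definition*}

The fibres of a chart have a common finite size $f$, and (C1) gives
\begin{equation}\label{eq:quadratic}
V(r)\asymp fr^2\qquad(r\ge2R).
\end{equation}
The aim of this section is to prove the following two results.

\begin{prop}\label{prop:geometry}
Every transitive graph $\G$ of superlinear growth satisfies one of the following.
\begin{enumerate}[label=(\alph*)]
\item $\G$ is amenable and $V(r)\gg r^3$ for all $r\in\N$.
\item $\G$ is non-amenable and $V(r)\gg r^7$ for all $r\in\N$.
\item For some $R\in\N$, $\G$ has an $R$-chart and $V(r)\gg r^{5/2}$ for all $r\le144R^2$.
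\end{enumerate}
\end{prop}

\begin{prop}\label{prop:finite}
Given $d$ and $R$, only finitely many transitive graphs of degree $d$, up to isomorphism, have an $R$-chart.
\end{prop}

\subsection{Construction of charts}

\begin{proof}[Proof of Proposition \ref{prop:geometry}]
A non-amenable graph does not have polynomial growth, so it satisfies (b) by Theorem \ref{thm:TT}(i) with $D=6$. Suppose that $\G$ is amenable. If $V(n)>\eps_2n^3$ for all $n\ge n_2$ then (a) holds. Otherwise let $n\ge n_2$ be minimal with $V(n)\le\eps_2n^3$, so that
\begin{equation}\label{eq:cubic}
V(r)\gg r^3\qquad(r\le n).
\end{equation}
Let $H$ and the abelian group $A$ be given by Theorem \ref{thm:TT}(ii), and write $\bar x$ for the image of $x$ in $\G/H$. The group $A$ acts freely with at most $12$ orbits, so it is quasi-isometric to $\G$. As it is two-generated and has superlinear growth, $A\cong\Z^2$.

Choose representatives of the $A$-orbits within distance $11$ of $\bar o$. For a vertex $x$ of $\G$, let $t(x)\in A$ be the element that takes one of these representatives to $\bar x$. The set $T=\{t\in A:\dist(\bar o,t\bar o)\le23\}$ is finite. It contains $t(x)-t(y)$ whenever $x\sim y$, and so it generates $A$. Choose $a,b\in T$ to maximise the absolute value of $\det(a,b)$. By Cramer's rule, every element of $T$ has coordinates in $[-1,1]$ with respect to the real basis $a,b$.

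Define $\pi(x)$ by taking the integer parts of the coordinates of $t(x)$ in this basis. The lower bound in (C1) follows. Let $\Gamma\le\Aut(\G)$ be the preimage of $\langle a,b\rangle$. An element of $\Gamma$ lying over $ia+jb$ translates $\pi$ by $(i,j)$, which gives (C2). Since $A$ is abelian, $a$ and $b$ move every vertex of $\G/H$ by at most $11+23+11=45$. Lifting paths to $\G$, we obtain
\begin{equation}\label{eq:orbit}
\dist(y,y')\le90|\pi(y)-\pi(y')|+n\qquad(y'\in\Gamma y).
\end{equation}

To remove the restriction $y'\in\Gamma y$, let $I<\infty$ be the number of $\Gamma$-orbits and let $\nu$ be the common size of the $H$-orbits. Each $\Gamma$-orbit meets each fibre of $\pi$ in exactly one $H$-orbit, so the fibres have size $I\nu$. By \eqref{eq:orbit}, $V(r)\gg I\nu r^2$ for all sufficiently large $r$. Theorem \ref{thm:TT}(i), whose exponent is exactly $2$ when $D=2$, therefore gives $V(n)\gg I\nu n^2$. A ball of radius $n$ contains at most $\nu(2n+1)^2$ points of each $\Gamma$-orbit, so it meets $\gg I$ orbits. Thus every ball of radius $n$ in the connected graph $\G/\Gamma$ contains a proportion $\gg1$ of its vertices, and that graph has diameter $O(n)$.

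Given $x$ and $y$, we can therefore find $y'\in\Gamma y$ with $|\pi(x)-\pi(y')|\le\dist(x,y')\ll n$. Together with \eqref{eq:orbit}, this proves (C1) for an integer $R\asymp n$.

Finally, \eqref{eq:cubic} gives $V(r)\gg r^3$ for $r\le2R$. For $2R\le r\le144R^2$, \eqref{eq:quadratic} gives $V(r)\gg(r/R)^2V(2R)\gg r^2R\gg r^{5/2}$.
\end{proof}

\subsection{Finiteness of the set of graphs with a chart at a given scale}

Proposition \ref{prop:finite} is a rigidity statement in the spirit of de la Salle and Tessera \cite{dlST}. To deal with infinite vertex stabilisers we use a descending chain argument of the kind familiar from Gr\"obner bases and from group shifts \cite{KS}.

Given graphs with charts $(\G,\pi)$ and $(\G',\pi')$ and a set $S\subseteq\Z^2$, an \emph{isomorphism over $S$} is an isomorphism of induced subgraphs $\pi^{-1}(S)\to\pi'^{-1}(S)$ that commutes with the charts.

\begin{lemma}\label{lem:rigid}
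For every transitive graph with a chart $(\G,\pi)$ there is a finite square $Q\subseteq\Z^2$ such that every transitive graph with a chart that is isomorphic to $(\G,\pi)$ over $Q$ is isomorphic to $\G$.
\end{lemma}
\begin{proof}
Let $K$ be the group of automorphisms of $\G$ that preserve $\pi$. Write $\le$, $\wedge$ and $\vee$ for the coordinatewise order, minimum and maximum on $\Z^2$. Let $\prec$ be the translation-invariant total order that compares first $z_1+z_2$ and then $z_1$. For $u\le z$ define the finite sets
\[
T(u,z)=\{w\ge u:w\preceq z\},\qquad T^-(u,z)=T(u,z)\setminus\{z\}.
\]
Let $K(u,z)$ be the set of permutations of $\pi^{-1}(z)$ induced by those elements of $K$ that are trivial over $T^-(u,z)$. This set shrinks as $u$ decreases. By (C2), its size is a function $k(z-u)$ of $z-u$ alone.

The function $k:\N_0^2\to\N$ is decreasing, so it has finitely many sublevel sets. Each has finitely many minimal elements, by Dickson's lemma. Hence there is $\mathbf s=(s,s)$, with $s\ge1$, such that $k(v)=k(v\wedge\mathbf s)$ for all $v$. It follows that
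\begin{equation}\label{eq:dickson}
K(u,z)=K(u\vee(z-\mathbf s),z)\qquad(u\le z).
\end{equation}
The fibres are finite, so by compactness there is $r\ge s$ such that every automorphism of $\G$ over $[-r,r]^2$ agrees over $[-s,s]^2$ with an element of $K$. Let $Q=[-r-s,r+s]^2$, and suppose that $(\G',\pi')$ is isomorphic to $(\G,\pi)$ over $Q$. By (C2), for each $z$ there is an isomorphism $\psi_z$ from $\G$ to $\G'$ over $z+Q$. By (C2) again and the choice of $r$,
\begin{equation}\label{eq:compatible}
\text{if $|w-z|\le s$ then $\psi_z^{-1}\psi_w$ agrees over $z+[-s,s]^2$ with an element of $K$.}
\end{equation}

For $z\in\N_0^2$ put $T_z=T(0\vee(z-\mathbf s),z)$, which is contained in $z+[-s,s]^2$. We construct a map $\varphi$ from $\G$ to $\G'$ over $\N_0^2$, one fibre at a time in the order $\prec$, in such a way that over each $T_z$ it agrees with an element of $\psi_zK$.

Suppose that this has been done for all points before $z$. Put $u=0\vee(z-\mathbf s)$, and let $\chi=\psi_z^{-1}\varphi$ over $T^-(u,z)$. It is enough to show that $\chi$ agrees there with some $\kappa\in K$, for we may then define $\varphi=\psi_z\kappa$ over $z$.

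We run through the points $w\in T^-(u,z)$ in order. Suppose that $\chi$ agrees with $\kappa\in K$ over $T^-(u,w)$, which is vacuous for the first point. Put $u'=u\vee(w-\mathbf s)$. Since $T(u',w)\subseteq T_w\cap T^-(u,z)$, the construction of $\varphi$ and \eqref{eq:compatible} show that $\chi$ agrees over $T(u',w)$ with some $\kappa'\in K$. The element $\kappa^{-1}\kappa'$ is trivial over $T^-(u',w)$. By \eqref{eq:dickson}, it therefore acts on $\pi^{-1}(w)$ in the same way as some $\kappa''\in K$ that is trivial over $T^-(u,w)$. Then $\chi$ agrees with $\kappa\kappa''$ over $T(u,w)$. This completes the induction, and hence the construction.

If $w\preceq z$ are points of $\N_0^2$ with $|w-z|\le1$, then both lie in $T_z$. By (C1), $\varphi$ is therefore an isomorphism over $\N_0^2$. The parts of $\G$ and $\G'$ over this quadrant contain corresponding balls of every radius. Since both graphs are transitive and locally finite, they are isomorphic.
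\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Suppose that $\G_n$ are pairwise non-isomorphic and have $R$-charts $\pi_n$. Root $\G_n$ in $\pi_n^{-1}(0)$. For each radius there are only finitely many possibilities for the ball about the root, labelled by $\pi_n$. Along a subsequence these labelled balls stabilise, giving a limit $(\G,\pi)$.

Condition (C1) passes to the limit. Automorphisms of $\G_n$ that move the root a bounded distance have subsequential limits, so $\G$ is transitive and (C2) holds as well. By (C1), for each finite square $Q$ the sets $\pi_n^{-1}(Q)$ lie within a bounded distance of the root. Lemma \ref{lem:rigid} now gives $\G_n\cong\G$ for all large $n$ in the subsequence, a contradiction.
\end{proof}

\section{Exchanging field for temperature}

In this section we prove two results that allow us to reduce the field at the price of a small increase in $\beta$.

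\begin{prop}[reducing the field]\label{prop:step}
Suppose that $\iota(\G)<1$. Let $\beta,\delta,h,h',m>0$ and $L,N\in\N$.
\begin{enumerate}[label=(\roman*)]
\item If $M(\beta,h)\ge m$, and some non-empty set $\Lambda$ of diameter at most $N$ in $\G$ has $|\partial\Lambda|\le h|\Lambda|$, then
\[
M_N(\beta+\delta,h')^2\ge m^2-Lh-\frac{2L}{m^2}\sqrt{\frac{(1+\beta)h}\delta}-\frac q{h'V(L)}.
\]
\item If $M_N(\beta,h)\ge m$, $L\le N$ and $V(3N)\le KV(N)$, then
\[
M_{6N}(\beta+\delta,h')^2\ge m^2-\frac{2KL}{m^2}\sqrt{\frac h\delta}-\frac{Kq}{h'V(L)}.
\]
\end{enumerate}
\end{prop}

\begin{prop}[removing the field on a non-amenable graph]\label{prop:nonamenable}
Suppose that $\G$ has degree $d$ and $\iota>0$. If $M(\beta,h)\ge m>0$ then
\[
M\Big(\beta+\frac{16dh}{m^4\iota^2},\,0\Big)\ge m.
\]
\end{prop}

\subsection{A correlation inequality}

Both results rest on the Potts version of the inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP}; see also \cite{Pf}. We include the proof, which uses Ginibre's duplicate variables \cite{Gin}.

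\begin{prop}\label{prop:MMP}
Let $J\ge J'\ge0$ be couplings on a finite set $W$, and write $\tau=\tau_J$, $\tau'=\tau_{J'}$ and $\Delta=\tau-\tau'$. Then for all $x,y,z\in W$,
\[
\big(\tau(x,z)\tau'(y,z)-\tau'(x,z)\tau(y,z)\big)^2\le\Delta(x,y)\min\{1,\Delta(x,z)+\Delta(y,z)\}.
\]
\end{prop}
\begin{proof}
Let $\theta,\theta'$ be independent Potts configurations with couplings $J,J'$. For $a\in\Z^W$ put $\langle a\rangle=\E\cos(a\cdot\theta)$ and $\langle a\rangle'=\E\cos(a\cdot\theta')$. The corresponding expectations of sines vanish by symmetry.

Consider the pairs $\varphi,\psi\in(\frac\pi q\Z/2\pi\Z)^W$ with $\varphi\equiv\psi$ modulo $\frac{2\pi}q$. The map $(\varphi,\psi)\mapsto(\theta,\theta')=(\varphi-\psi,\varphi+\psi)$ is a surjective homomorphism onto the group of pairs of spin configurations. We may therefore realise $(\theta,\theta')$ as the image of a random pair $(\varphi,\psi)$ whose law is the normalised pullback. Write $\varphi_e=\varphi_u-\varphi_v$ for $e=uv$, and similarly for $\psi$ and $\theta$. Since $\1[\theta_e=0]=\frac1q\sum_{k=0}^{q-1}\cos k\theta_e$, this law is proportional to
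\[
\1[\varphi\equiv\psi]\exp\Big(\frac1q\sum_e\sum_{k=0}^{q-1}\big[(J_e+J_e')\cos k\varphi_e\cos k\psi_e+(J_e-J_e')\sin k\varphi_e\sin k\psi_e\big]\Big).
\]
By the Schur product theorem this is a symmetric positive semidefinite kernel in $(\varphi,\psi)$. Hence the bilinear form $(F,G)=2\E[F(\varphi)G(\psi)]$ satisfies the Cauchy--Schwarz inequality.

Let $S_a(\varphi)=\sin(a\cdot\varphi)$. The product formula for sines gives
\[
(S_a,S_a)=\langle a\rangle-\langle a\rangle',\qquad(S_{a+b},S_{a-b})=\langle a\rangle\langle b\rangle'-\langle a\rangle'\langle b\rangle,
\]
and so
\[
\big(\langle a\rangle\langle b\rangle'-\langle a\rangle'\langle b\rangle\big)^2\le\big(\langle a-b\rangle-\langle a-b\rangle'\big)\big(\langle a+b\rangle-\langle a+b\rangle'\big).
\]
Now $\langle a\rangle$ is the random-cluster probability that $a$ sums to $0$ modulo $q$ on every cluster. Take $a=\1_x-\1_z$ and $b=\1_y-\1_z$. Then $\langle a\rangle=\tau(x,z)$, $\langle b\rangle=\tau(y,z)$ and $\langle a-b\rangle=\tau(x,y)$. As $q\ge3$, the number $\langle a+b\rangle$ is the probability of $\{x\lr z\}\cap\{y\lr z\}$. The last factor above is thus at most $1$. It is also at most $\Delta(x,z)+\Delta(y,z)$, by inclusion--exclusion and the fact that $\{x\lr z\}\cup\{y\lr z\}$ is increasing.
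\end{proof}

\subsection{From magnetisation to correlation and back}

Recall the random geodesic $\gamma$ from $x$ to $y\in B(x,L)$ defined before Lemma \ref{lem:paths}.

\begin{lemma}\label{lem:transfer}
Suppose that $\iota(\G)<1$, that $A\subseteq\Lambda$ are finite, and that $\mu_{\Lambda,\beta,\hh}\ge m>0$ on $A$. Then for all $\delta>0$ and $L\in\N$,
\[
\sum_{x\in A}\E_x\Big[\1[\gamma\subseteq A]\big(m^2-\tau_{\Lambda,\beta+\delta,0}(x,y)\big)_+\Big]\le\frac{2L}{m^2}\sqrt{\frac{|A|\,\|\hh\|_1}\delta}.
\]
\end{lemma}
\begin{proof}
The function $b\mapsto\log Z_\Lambda(b,\hh)-\log Z_\Lambda(b,0)$ takes values in $[0,\|\hh\|_1]$, so its derivative is at most $\|\hh\|_1/\delta$ at some $b\in[\beta,\beta+\delta]$. Put $\tau=\tau_{\Lambda,b,\hh}$, $\tau'=\tau_{\Lambda,b,0}$ and $\Delta=\tau-\tau'\ge0$. The derivative equals $\frac{q-1}q\sum_e\Delta(e)$, where $e$ runs over the edges inside $\Lambda$. Hence
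\begin{equation}\label{eq:energy}
\sum_e\Delta(e)\le2\|\hh\|_1/\delta.
\end{equation}

By FKG, $\tau\ge m^2$ on $A\times A$. Fix $x\in A$, and put $\rho(z)=\tau'(x,z)/\tau(x,z)$ for $z\in A$. Then $\rho(x)=1$, and Proposition \ref{prop:MMP} gives $|\rho(z)-\rho(z')|\le m^{-4}\Delta(z,z')^{1/2}$. So if $\gamma\subseteq A$ then
\[
\tau_{\Lambda,\beta+\delta,0}(x,y)\ge\tau'(x,y)\ge m^2\rho(y)\ge m^2-m^{-2}\sum_{z\in\gamma\setminus\{y\}}\Delta_z^{1/2},
\]
where $\Delta_z$ is the sum of $\Delta(e)$ over the edges $e\ni z$ inside $\Lambda$. By Lemma \ref{lem:paths} and Cauchy--Schwarz, the sum in the statement is at most
\[
\frac L{m^2}\sum_{z\in A}\Delta_z^{1/2}\le\frac L{m^2}\Big(2|A|\sum_e\Delta(e)\Big)^{1/2}.
\]
Now apply \eqref{eq:energy}.
\end{proof}

\begin{lemma}\label{lem:back}
Let $h>0$ and $\bar\mu=\max_{x\in\Lambda}\mu_{\Lambda,\beta,h}(x)$. Then
\[
\sum_{x,y\in\Lambda}\big(\tau_{\Lambda,\beta,0}(x,y)-\bar\mu^2\big)_+\le\frac{q|\Lambda|}h.
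\]
\end{lemma}
\begin{proof}
Work in the field $s\in[0,h]$, and abbreviate $\tau_s=\tau_{\Lambda,\beta,s}$ and $\mu_s=\mu_{\Lambda,\beta,s}$. Let $c_{xy}$ be the covariance of the events $x\lr\gh$ and $y\lr\gh$, which is non-negative by FKG. Let $p_{xy}$ be the probability that $x$ and $y$ share a cluster not containing $\gh$. Then
\[
c_{xy}+p_{xy}=\tau_s(x,y)-\mu_s(x)\mu_s(y)\ge\big(\tau_0(x,y)-\bar\mu^2\big)_+.
\]
Conditioning on the clusters gives
\[
\Cov\big(\1[\theta_x=\theta_\gh],\1[\theta_y=\theta_\gh]\big)=\frac{(q-1)^2}{q^2}c_{xy}+\frac{q-1}{q^2}p_{xy}.
\]
By \eqref{eq:deriv}, it follows that $\frac{\mathrm d}{\mathrm ds}\sum_x\mu_s(x)\ge\frac1q\sum_{x,y}(c_{xy}+p_{xy})$. Integrate over $[0,h]$, and use $\sum_x\mu_h(x)\le|\Lambda|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
In each part we put $\tau=\tau_{\Lambda,\beta+\delta,0}$ and $\bar\mu=\max_x\mu_{\Lambda,\beta+\delta,h'}(x)$, and use
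\begin{equation}\label{eq:split}
m^2-\bar\mu^2\le\Prob_x(\gamma\not\subseteq A)+\E_x\Big[\1[\gamma\subseteq A]\Big(\big(m^2-\tau(x,y)\big)_++\big(\tau(x,y)-\bar\mu^2\big)_+\Big)\Big].
\end{equation}
Since $y$ is uniform in a set of size $V(L)$, Lemma \ref{lem:back} shows that the last term contributes at most $q|\Lambda|/(h'V(L))$ when summed over $x\in A$.

For (i), take $A=\Lambda$ and let $\hh$ be the wired field \eqref{eq:wired}. Then $\|\hh\|_1\le(1+\beta)h|\Lambda|$, and Lemma \ref{lem:transfer} applies by \eqref{eq:sandwich}. Lemma \ref{lem:paths} gives $\sum_{x\in\Lambda}\Prob_x(\gamma\not\subseteq\Lambda)\le L|\partial\Lambda|$. Average \eqref{eq:split} over $x\in\Lambda$, and note that $\bar\mu\le M_N(\beta+\delta,h')$ because $\Lambda\subseteq B(x,N)$ for all $x\in\Lambda$.

For (ii), take $\Lambda=B(o,3N)$, $A=B(o,2N)$ and $\hh=h$. Since $B(z,N)\subseteq\Lambda$ for $z\in A$, Lemma \ref{lem:transfer} applies. If $x\in B(o,N)$ then $\gamma\subseteq A$, so
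\begin{equation}\label{eq:freebox}
\frac1{V(N)}\sum_{x\in B(o,N)}\E_x\big(m^2-\tau_{B(o,3N),\beta+\delta,0}(x,y)\big)_+\le\frac{2KL}{m^2}\sqrt{\frac h\delta}.
\end{equation}
Average \eqref{eq:split} over $x\in B(o,N)$, and note that $\bar\mu\le M_{6N}(\beta+\delta,h')$.
\end{proof}

\subsection{The non-amenable case}

We compare two partial derivatives and integrate along a line, as Aizenman and Grimmett \cite{AG} do in a different setting.

\begin{proof}[Proof of Proposition \ref{prop:nonamenable}]
Fix a finite set $\Lambda$, identify its complement with $\gh$, and write $\mu$ for the wired magnetisation, with $\mu(\gh)=1$. We claim that at any values of the parameters for which $\min\mu\ge m/2$, we have
\begin{equation}\label{eq:PDI}
\frac{\partial\mu(v)}{\partial\beta}\ge\frac{m^4\iota^2}{16d}\,\frac{\partial\mu(v)}{\partial h}\qquad(v\in\Lambda).
\end{equation}
Fix $v$, and let $u(x)\ge0$ and $D(x,y)\ge0$ be the derivatives of $\mu(x)$ and $\tau(x,y)$ with respect to $J_{v\gh}$. By \eqref{eq:deriv}, the derivatives in \eqref{eq:PDI} are $\sum_eD(e)$ and $\sum_xu(x)$, where $e$ runs over the edges meeting $\Lambda$.

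Apply Proposition \ref{prop:MMP} with $z=\gh$ to couplings that differ by $t$ on $v\gh$, divide by $t^2$, and let $t\to0$. This gives
\[
\big(u(x)\mu(y)-\mu(x)u(y)\big)^2\le D(x,y)\big(u(x)+u(y)\big).
\]
The function $\rho=u/\mu$ vanishes outside $\Lambda$ and satisfies $\rho\ge u$. Applying the definition of $\iota$ to its level sets, and then Cauchy--Schwarz, we obtain
\[
\iota\sum_x\rho(x)\le\sum_{e=xy}|\rho(x)-\rho(y)|\le\frac4{m^2}\Big(\sum_eD(e)\Big)^{1/2}\Big(d\sum_x\rho(x)\Big)^{1/2}.
\]
This proves \eqref{eq:PDI}.

Now move the parameters along $(\beta+16dt/(m^4\iota^2),\,h-t)$ for $0\le t\le h$. Initially $\min\mu\ge m$, by \eqref{eq:sandwich}. By \eqref{eq:PDI}, every $\mu(v)$ is non-decreasing for as long as $\min\mu\ge m/2$. By continuity, $\min\mu\ge m$ throughout. Take $t=h$, and then the infimum over $\Lambda$.
\end{proof}

\section{Percolation in the two-dimensional regime}

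In this section we show that on a graph with a chart, order in a single free ball is enough for percolation. The argument is a block renormalisation in the style of Pisztora \cite{Pis}. We identify clusters in neighbouring blocks by their densities.

\begin{prop}\label{prop:blocks}
Let $m\in(0,1]$. If $\eta>0$ is small enough in terms of $m$, then for all $d\in\N$ and $h>0$ there is $N_0=N_0(q,d,h,\eta)$ with the following property. Suppose that $\G$ has degree $d$ and an $R$-chart, and that $N\ge\max\{N_0,2R\}$. Suppose also that for some $m_0\in[m,1]$ we have $M(\beta,h)\le m_0+\eta$ and
\begin{equation}\label{eq:blockhyp}
\frac1{V(N)^2}\sum_{x\in B(o,N)}\ \sum_{y\in B(x,N)}\big(m_0^2-\tau_{B(o,3N),\beta,0}(x,y)\big)_+\le\eta.
\end{equation}
Then $\bw(\G)\le\beta$.
\end{prop}

We first need an upper bound on densities. For a finite set $U$, let $U^*$ be the random set of vertices of $U$ that are joined by an open path inside $U$ to an endpoint of an edge of $\partial U$.

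\begin{lemma}\label{lem:density}
Consider the model at inverse temperature $\beta$ with zero field, conditioned arbitrarily on the edges not inside $U$. For all $h,\eta>0$, the probability that $|U^*|>(M(\beta,h)+\eta)|U|$ is at most $q^{2|\partial U|}e^{-h\eta|U|/2}$.
\end{lemma}
\begin{proof}
With $\E$ denoting expectation under the free measure on $U$ with zero field, we have
\[
\frac{Z_U(\beta,h)}{Z_U(\beta,0)}=\E\prod_C\frac{e^{h|C|}+q-1}q,
\]
where $C$ runs over the clusters in $U$. Each factor is at least $e^{h|C|}/q$, and also at least $e^{h|C|/q}$ by convexity. Use the first bound for the at most $|\partial U|$ clusters that make up $U^*$, and the second for the rest. Comparing with \eqref{eq:pressure} gives
\[
\E\exp\Big(\frac{q-1}qh\big(|U^*|-M(\beta,h)|U|\big)\Big)\le q^{|\partial U|}.
\]
The lemma follows from Markov's inequality and comparison of boundary conditions.
\end{proof}

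\begin{proof}[Proof of Proposition \ref{prop:blocks}]
Let $s=\lfloor N/360\rfloor$, and for $z\in\Z^2$ put $U_z=\pi^{-1}(sz+[0,s)^2)$. These sets are disjoint and have a common size $u\ge s^2$. By \eqref{eq:quadratic} we have $u\gg V(N)$, and by (C1) we have $|\partial U_z|\le4du/s$.

Put $\bar m=m_0+2\eta$, and call $z$ \emph{sparse} if $|U_z^*|\le\bar mu$. If $N_0$ is large enough then Lemma \ref{lem:density} shows that $z$ is sparse with probability at least $1-\eta$, whatever the state of the edges not inside $U_z$.

Let $e=zz'$ be an edge of $\Z^2$. By (C1), the set $U_z\cup U_{z'}$ has diameter at most $180s+R\le N$. Let $\Lambda_e$ be a ball of radius $3N$ centred in $U_z$. Let $X_e$ be the proportion of pairs in $U_z\times U_{z'}$ that are joined by an open path inside $\Lambda_e$. All such pairs lie in $U_z^*\times U_{z'}^*$, so $X_e\le\bar m^2$ when $z$ and $z'$ are sparse.

Under the free measure on $\Lambda_e$, hypothesis \eqref{eq:blockhyp} gives $\E X_e\ge\bar m^2-O(\eta)$. We also have $\E(X_e-\bar m^2)_+\le2\eta$. Hence $\E(\bar m^2-X_e)_+\ll\eta$, and $X_e>\frac34\bar m^2$ with probability $1-O(\eta/m^2)$. This event is increasing, so the same bound holds under every boundary condition.

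Call $e$ \emph{good} if both its endpoints are sparse and $X_e>\frac34\bar m^2$. This event depends only on the edges inside $\Lambda_e$, and it has conditional probability $1-O(\eta/m^2)$ given all other edges. By (C1), each $\Lambda_e$ meets only $O(1)$ of the others. So the probability that $\ell$ given edges of $\Z^2$ all fail to be good is at most $(C\eta/m^2)^{c\ell}$, for absolute constants $c,C>0$. This holds in every large finite volume, and hence under the wired measure on $\G$. There are at most $\ell3^\ell$ dual circuits of length $\ell$ around the origin of $\Z^2$. For $\eta$ small enough in terms of $m$, there is therefore an infinite path of good edges with positive probability.

It remains to see that such a path gives an infinite cluster. Let $e=zz'$ be good. For each cluster $C$ of the configuration restricted to $\Lambda_e$, put
\[
a_C=\frac{|C\cap U_z^*|}{\bar mu},\qquad b_C=\frac{|C\cap U_{z'}^*|}{\bar mu}.
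\]
Then $\sum a_C\le1$, $\sum b_C\le1$ and $\sum a_Cb_C>\frac34$. Some $C$ thus has $b_C>\frac34$. For this cluster $\frac34<a_C+(1-b_C)$, so $a_C>\frac12$. Hence $C$ contains more than half of each of $U_z^*$ and $U_{z'}^*$. The clusters obtained in this way from consecutive good edges must intersect, as required.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
It is enough to obtain $\bw(\G)\le\beta+2\eps$. Fix $\eta\le m^2/2$ that is small enough for Proposition \ref{prop:blocks} and has $1/\eta\in\N$. For $k\in\N$ put
\[
L_k=36^k,\qquad h_k=L_k^{-9/4},\qquad\delta_k=L_k^{-1/8}.
\]
Then $L_kh_k\le L_k^{-1/16}$ and $L_k\sqrt{h_k/\delta_k}=L_k^{-1/16}$. Moreover, $1/(h'V(L_k))\ll L_k^{-1/4}$ in each of the following two situations:
\[
h'=h_{k+1}\ \text{ and }\ V(L_k)\gg L_k^{5/2};\qquad\qquad h'=h_k^3\ \text{ and }\ V(L_k)\gg L_k^7.
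\]
We will apply Proposition \ref{prop:step} and \eqref{eq:freebox} only with $(L,h,\delta)=(L_k,h_k,\delta_k)$ in one of these situations. The constant $K$ will be absolute, the inverse temperature at most $\beta+\eps$, and the magnetisation at least $m/2$. The total error is then at most $C_1L_k^{-1/16}$ for some $C_1=C_1(q,\beta,\eps,m)$. Choose $k_0$ so large that
\begin{equation}\label{eq:k0}
C_1\sum_{k\ge k_0}L_k^{-1/16}\le\eta,\qquad\sum_{k\ge k_0}\delta_k\le\eps\eta,\qquad\frac{256\,d\,h_k^3}{m^4h_{k+1}^2}\le\eps\quad(k\ge k_0).
\end{equation}
We will take $h\le h_{k_0}^3$, with one further restriction in the last case below.

Suppose that $M(\beta,h)\ge m$. The function $M(\cdot,h_{k_0})$ is increasing with values in $[0,1]$. So there is an interval $[\beta',\beta'']\subseteq[\beta,\beta+\eps]$ of length $\eps\eta$ such that
\begin{equation}\label{eq:pigeon}
M(\beta'',h_{k_0})\le M(\beta',h_{k_0})+\eta.
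\end{equation}
Set $\beta_{k_0}=\beta'$ and $m_{k_0}=M(\beta',h_{k_0})\ge m$, and define
\[
\beta_{k+1}=\beta_k+\delta_k,\qquad m_{k+1}^2=m_k^2-C_1L_k^{-1/16}.
\]
By \eqref{eq:k0}, we have $\beta_k\le\beta''$ and $m_k\ge m/2$ for all $k\ge k_0$. We now consider the alternatives of Proposition \ref{prop:geometry}.

\medskip\noindent\emph{Case (a).} Sets with arbitrarily small ratio $|\partial\Lambda|/|\Lambda|$ exist, and $M\ge M_N$ for every $N$. Proposition \ref{prop:step}(i) therefore gives $M(\beta_k,h_k)\ge m_k$ for all $k\ge k_0$, by induction. By \eqref{eq:rightcts}, $M(\beta+\eps,0)\ge m/2$.

\medskip\noindent\emph{Case (b).} Let $k\ge k_0$ be minimal with $h_{k+1}\le\iota$. We claim that
\[
M(\beta+\eps,h_k^3)\ge m/2.
\]
If $k=k_0$ this follows from the hypothesis. Otherwise $\iota<h_k<1$, so Proposition \ref{prop:step}(i) is available at each of the fields $h_{k_0},\ldots,h_k$. As in case (a) we obtain $M(\beta_k,h_k)\ge m_k$. One more application, now with $h'=h_k^3$ and using $V(L_k)\gg L_k^7$, proves the claim. Proposition \ref{prop:nonamenable} and the last condition in \eqref{eq:k0} then give $M(\beta+2\eps,0)\ge m/2$.

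\medskip\noindent\emph{Case (c), with $R\ge R_0$.} Here $R_0$ is a large constant depending only on $q,d,\eta$ and $k_0$. By \eqref{eq:quadratic}, $\G$ is amenable and $V(3N)\ll V(N)$ for all $N\ge2R$. Let $j$ be minimal with $6^j\ge2R$, and put $N_k=6^{j+k}$. We may assume that $j>k_0$. For $k_0\le k\le j$ we have
\[
L_k\le N_k,\qquad N_k\ge6R,\qquad L_k\le144R^2.
\]
The last inequality gives $V(L_k)\gg L_k^{5/2}$.

Some integer $r\in[2R,3R)$ satisfies $V(r+1)-V(r)\le V(3R)/R\ll V(r)/R$. The ball $\Lambda=B(o,r)$ has diameter at most $6R$ and $|\partial\Lambda|\ll d|\Lambda|/R$. For large $R_0$, Proposition \ref{prop:step}(i) applies to it at the field $h_{k_0}$, and gives
\[
M_{N_k}(\beta_k,h_k)\ge m_k
\]
for $k=k_0+1$. Proposition \ref{prop:step}(ii) then gives the same inequality for all $k_0<k\le j$, by induction.

At $k=j$ the distance $L_j$ has caught up with the radius $N_j$. Apply \eqref{eq:freebox} with $L=N=L_j$. Since $\beta_{j+1}\le\beta''$ and $m_{k_0}^2-m_j^2+C_1L_j^{-1/16}\le\eta$, we obtain \eqref{eq:blockhyp} at inverse temperature $\beta''$ with $m_0=m_{k_0}$. For large $R_0$ we also have $N\ge N_0(q,d,h_{k_0},\eta)$. By \eqref{eq:pigeon} and Proposition \ref{prop:blocks}, $\bw(\G)\le\beta''$.

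\medskip\noindent\emph{Case (c), with $R<R_0$.} By Proposition \ref{prop:finite} there are only finitely many such graphs. For each one with $\bw>\beta$, \eqref{eq:rightcts} shows that $M(\beta,h)<m$ for all small $h$. We choose $h$ small enough to exclude all of these. This is not circular, since $R_0$ does not depend on $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:DT}(ii), only the last inequality needs proof. Let $\beta>\bfr(\G)$ and $\eps>0$, and let $2m>0$ be the free percolation probability of $\G$ at $\beta$. Let $d$ be the degree of $\G$, and take $h$ from Theorem \ref{thm:criterion}.

Consider the model on $B(o,N)$ with field $h$, and let $C$ be the cluster of $o$ when the pairs containing $\gh$ are ignored. Given the states of the edges of $\G$, the probability that $o\lr\gh$ is
\[
\frac{e^{h|C|}-1}{e^{h|C|}+q-1},
\]
which increases to $1$ with $|C|$. The law of those edges dominates the free measure on $B(o,N)$ with zero field. Hence $\lim_NM_N(\beta,h)\ge2m$ in $\G$, and we may fix $N$ with $M_N(\beta,h)\ge m$.

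This inequality involves only one ball, so it also holds in $\G_n$ for all large $n$. By \eqref{eq:sandwich} and Theorem \ref{thm:criterion}, we have $\bw(\G_n)\le\beta+\eps$ for all large $n$.
\end{proof}

\section{Graphs of large girth}\label{sec:girth}

In this section we prove Theorem \ref{thm:tree}. Now $q>2$ is real, and implied constants may depend on $q$, $d$ and $\beta$. The reduction to an Ising model is the rank-two approximation of Bencs, Borb\'enyi and Csikv\'ari \cite{BBC}, which we use here mainly as a stochastic domination. The treatment of the Ising model by Griffiths' inequality follows Dembo and Montanari \cite{DM}.

\subsection{Comparison with an Ising model}

Put $w=e^\beta-1$, $a=1+w$ and $b=1+w/(q-1)$, and define $J>0$ and $\alpha$ by
\[
e^{4J}=ab,\qquad e^{2\alpha}=(q-1)(b/a)^{d/2}.
\]
The ratio $a/b$ increases with $\beta$ from $1$ towards $q-1$. One checks that $\alpha=0$ at $\beta=\beta_*$, so $\alpha>0$ for $\beta<\beta_*$. We consider the Ising model with weights $\exp(J\sum_{xy}\sigma_x\sigma_y+\alpha\sum_x\sigma_x)$, and write $\langle\cdot\rangle^-_{\Lambda,\alpha}$ and $\langle\cdot\rangle^0_{\Lambda,\alpha}$ for its expectations with minus and free boundary conditions.

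\begin{lemma}\label{lem:ising}
For every finite set $\Lambda$ in a $d$-regular graph and every $x\in\Lambda$,
\[
\frac1q+\frac{q-1}q\muw_{\Lambda,\beta,0}(x)\le\frac{1-\langle\sigma_x\rangle^-_{\Lambda,\alpha}}2.
\]
Equality holds if the graph is a tree.
\end{lemma}
\begin{proof}
Colour the wired cluster red, and colour each other cluster red independently with probability $1/q$. The left-hand side is the probability that $x$ is red. For $X\subseteq\Lambda$ let $Y(X)=\sum_\omega w^{|\omega|}(q-1)^{k(\omega)}$, summed over the sets $\omega$ of edges inside $X$. The probability that the red subset of $\Lambda$ is $S$ is proportional to $a^{n(S)}Y(\Lambda\setminus S)$. Here $n(S)$ counts the edges meeting $\Lambda$ with both ends red, vertices outside $\Lambda$ being red.

Adding an isolated vertex multiplies $Y$ by $q-1$. Since $q-1\ge1$, adding an edge multiplies it by at least $b$, with equality if the edge is a bridge. So if $v$ has $k$ red neighbours, the conditional odds that $v$ is red, given all other colours, are at most
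\[
\frac{a^k}{(q-1)b^{d-k}}=e^{-2\alpha-2J(d-2k)},
\]
with equality on a tree. These are the Ising odds that $\sigma_v=-1$ when $v$ has $k$ minus neighbours, and they increase with $k$. Holley's theorem \cite[Theorem 4.8]{GHM} shows that the red set is dominated by the minus set. On a tree the two laws coincide.
\end{proof}

Let $\xi(u)=\operatorname{artanh}(\tanh J\tanh u)$. This function is odd, increasing and bounded, and it is strictly concave on $[0,\infty)$. On a ball in $T_d$, summing out the spins one generation at a time transforms the effective field by $u\mapsto\alpha+(d-1)\xi(u)$. If $u$ is the resulting field at the neighbours of the centre, the magnetisation at the centre is $\tanh(\alpha+d\xi(u))$.

Define $u_0>0$ by $e^{2u_0}=(q-1)\sqrt{b/a}$. Using $e^{2\xi(u)}=(e^{2J+2u}+1)/(e^{2u}+e^{2J})$, we find that $e^{2\xi(u_0)}=\sqrt{a/b}$ and
\begin{equation}\label{eq:fixed}
\alpha+(d-1)\xi(u_0)=u_0,\qquad\tanh(\alpha+d\xi(u_0))=1-\frac2q,\qquad\xi'(u_0)=\frac w{w+q}.
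\end{equation}

\subsection{Proof of Theorem \ref{thm:tree}}

\paragraph{The critical points of the tree.}
At $\beta=\beta_*$ we have $(d-1)\xi(u_0)=u_0$. Strict concavity gives $(d-1)\xi'(u_0)<1$. The free measure on $T_d$ is Bernoulli percolation with parameter $w/(w+q)=\xi'(u_0)$, so $\beta_*<\bfr(T_d)$.

Let $u_1$ be half the value of $u_0$ at $\beta_*$. Strict concavity also gives $(d-1)\xi(u_1)>u_1$ at $\beta_*$. By continuity, for some $\beta<\beta_*$ we have $\alpha+(d-1)\xi(-u_1)\le-u_1$. With minus boundary conditions the recursion starts at $-\infty$, and so it never exceeds $-u_1$. The magnetisation at the centre of every ball is therefore negative. The equality case of Lemma \ref{lem:ising} gives $\frac1q+\frac{q-1}qM(\beta,0)\ge\frac12$. Since $q>2$, it follows that $\bw(T_d)\le\beta<\beta_*$.

\paragraph{The lower bound for amenable graphs.}
Fix $0<\beta<\beta_*$, so that $\alpha>0$. Let $t_\ell(\alpha)$ be the Ising magnetisation at the centre of the ball of radius $\ell$ in $T_d$, with free boundary conditions. The recursion now starts at $\alpha$ and increases to its positive fixed point, which is unique by concavity. By \eqref{eq:fixed}, $t_\ell(\alpha)\to1-2/q$ as $\ell\to\infty$.

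Let $\G$ be an amenable transitive graph whose ball of radius $\ell$ is that of $T_d$. Let $0<\alpha'<\alpha$, and keep $J$ fixed. The logarithm of the Ising partition function of $\Lambda$ is convex in the field, and a change of boundary conditions alters it by $O(|\partial\Lambda|)$. Comparing difference quotients over $[\alpha',\alpha]$ gives
\[
\sum_{x\in\Lambda}\langle\sigma_x\rangle^-_{\Lambda,\alpha}\ge\sum_{x\in\Lambda}\langle\sigma_x\rangle^0_{\Lambda,\alpha'}-\frac{O(|\partial\Lambda|)}{\alpha-\alpha'}.
\]
By Griffiths' inequalities, each term in the second sum is non-negative, and is at least $t_\ell(\alpha')$ if $B(x,\ell)\subseteq\Lambda$. Apply Lemma \ref{lem:ising}, let $|\partial\Lambda|/|\Lambda|\to0$, and then let $\alpha'\uparrow\alpha$. We obtain
\[
\frac1q+\frac{q-1}qM(\beta,0)\le\frac{1-t_\ell(\alpha)}2.
\]
The right-hand side tends to $1/q$ as $\ell\to\infty$. So the wired percolation probability of $\G_n$ at $\beta$ tends to $0$, and Theorem \ref{thm:DT}(i) gives $\liminf_n\bw(\G_n)\ge\beta$. Now let $\beta\uparrow\beta_*$.

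\paragraph{The upper bound for integer $q$.}
Take $\beta=\beta_*$ and fix $h>0$. Let $\Lambda$ be a finite set in an amenable transitive graph of degree $d$ and girth $g$. Write $e(X)$ for the number of edges inside $X$, and for $S\subseteq\Lambda$ put
\[
\lambda(S)=a^{e(S)}(q-1)^{|\Lambda\setminus S|}\,b^{e(\Lambda\setminus S)}.
\]
Summing over the set $S$ of vertices with spin $0$, and bounding $Y$ as in the proof of Lemma \ref{lem:ising}, we get
\[
Z_\Lambda(\beta,h)=\sum_Se^{h|S|}a^{e(S)}Y(\Lambda\setminus S)\ge\sum_Se^{h|S|}\lambda(S).
\]

In the other direction we follow \cite{BBC}. We have $Z_\Lambda(\beta,0)=\sum_\omega w^{|\omega|}q^{k(\omega)}$, and at most $|\Lambda|/g$ clusters of $\omega$ contain a cycle. For each of the remaining clusters expand $q=1+(q-1)$, and let $X=\Lambda\setminus S$ be the union of those that receive $q-1$. The edges inside $S$ contribute at most $a^{e(S)}$. The forests on $X$ contribute at most $\sum_\omega w^{|\omega|}(q-1)^{|X|-|\omega|}=(q-1)^{|X|}b^{e(X)}$. Hence
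\[
Z_\Lambda(\beta,0)\le q^{|\Lambda|/g}\sum_S\lambda(S).
\]

At $\beta_*$ we have $(a/b)^{d/2}=q-1$. Also, $e(S)-e(\Lambda\setminus S)$ differs from $\frac d2(|S|-|\Lambda\setminus S|)$ by at most $|\partial\Lambda|$. It follows that $|\log\lambda(S)-\log\lambda(\Lambda\setminus S)|\ll|\partial\Lambda|$. Pairing each $S$ with its complement, we conclude that
\[
\log\frac{Z_\Lambda(\beta,h)}{Z_\Lambda(\beta,0)}\ge\Big(\frac h2-\frac{\log q}g\Big)|\Lambda|-O(|\partial\Lambda|).
\]
Compare this with \eqref{eq:pressure}, and let $|\partial\Lambda|/|\Lambda|\to0$. This gives
\[
\frac1q+\frac{q-1}qM(\beta_*,h)\ge\frac12-\frac{\log q}{gh}.
\]
Since $q\ge3$ and the girth of $\G_n$ tends to infinity, for each fixed $h>0$ we have $M(\beta_*,h)\ge\frac15$ in $\G_n$ for all large $n$. Theorem \ref{thm:criterion} now gives $\limsup_n\bw(\G_n)\le\beta_*$.\qed

\end{document}
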